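\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\CC}{\mathbb C}
\newcommand{\FF}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\fg}{\mathfrak g}
\newcommand{\mono}{\mathsf M}
\newcommand{\ip}[1]{\langle #1\rangle}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Hom}{Hom}

\title{The integral monodromy of Galois covers\\ with few branch points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
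Let $G$ be any finite group. We prove that almost all $G$-covers of the projective line with a little more than $14\log_2|G|$ branch points have arithmetic monodromy, and that their $\ZZ/\ell$ monodromy contains the commutator subgroup of the $G$-equivariant symplectic group for every prime $\ell\nmid 2|G|$. If the branch cycles have a spectral gap, a number of branch points independent of $G$ gives Zariski density. For an indecomposable cover, moving one simple branch point is enough. Examples show that no bounded number of branch points suffices in general.

\noindent{\bf keywords} monodromy, Hurwitz space, Galois cover, expander, Jacobian
\end{abstract}

\section{Introduction}

Let $G$ be a nontrivial finite group. A $G$-cover $X\to\PP^1$ with $n$ labeled branch points is described by its branch cycles $\gamma=(\gamma_1,\dots,\gamma_n)$, which generate $G$ and have product one. As the branch points move, $X$ sweeps out a component $\cM^\gamma$ of the moduli space of $G$-covers. The fundamental group of $\cM^\gamma$ acts on the homology of $X$, preserving the intersection form and commuting with $G$. Its image is a subgroup
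\[
\mono(\gamma)\subseteq \Sp(H_1(X,\ZZ))^G,
\]
and we write $\mono_\ell(\gamma)$ for the reduction modulo $\ell$. One expects these groups to be large. Achter and Pries \cite{AP} confirmed this modulo $\ell$ for $G=\ZZ/2$ and $G=\ZZ/3$.

Here we treat all finite groups, and ask how few branch points are needed. A \emph{random} $\gamma$ is chosen uniformly among the $n$-tuples in $G$ with product one. The first result says that the number of branch points need only be logarithmic in $|G|$. This order of magnitude is optimal, since $(\ZZ/2)^m$ needs $m$ generators.

\paragraph{Theorem \ref{thrandom}}
{\it Let $n\ge 8$ and $L=\lfloor (n-1)/7\rfloor$. With probability at least $1-7|G|^2/(2^L-1)$, a random $\gamma$ generates $G$; the group $\mono(\gamma)$ has finite index in $\Sp(H_1(X,\ZZ))^G$; and $\mono_\ell(\gamma)$ contains the commutator subgroup of $\Sp(H_1(X,\ZZ/\ell))^G$ for every prime $\ell\nmid 2|G|$.}

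\medskip

The second result does not depend on the size of $G$ at all. An irreducible unitary representation $V$ of $G$ gives a piece $W_V=(H^1(X,\CC)\otimes V)^G$ of the cohomology. Call the monodromy on $W_V$ \emph{big} if its Zariski closure has identity component $\Sp(W_V)$, ${\rm SO}(W_V)$ or ${\rm SL}(W_V)$, according as $V$ is orthogonal, symplectic or not self-dual. For a \emph{block} $B$, that is, a set of consecutive indices, define the spectral gap
\[
\epsilon_V(B)=\min_{|v|=1}\ \frac1{|B|}\sum_{i\in B}|\gamma_iv-v|^2 .
\]

\paragraph{Theorem \ref{thexp}}
{\it There is an absolute constant $C_0$ such that, if $\sum_k\epsilon_V(B_k)>C_0$ for some disjoint blocks $B_k$, then the monodromy on $W_V$ is big.}

\medskip

Consequently, for random covers, $O(\log\dim V)$ branch points suffice for a given $V$. A bounded number suffices for simple groups of Lie type of bounded rank, and for random covers of large degree (Corollary \ref{corexp}). In one important case a single moving point is enough.

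\paragraph{Theorem \ref{thsimple}}
{\it Let $Y\to\PP^1$ be an indecomposable cover of genus $g\ge1$ with a simple branch point. The monodromy obtained by moving that point alone is Zariski dense in $\Sp_{2g}$.}

\medskip

Most earlier results concern cyclic covers. Besides \cite{AP}, see A'Campo \cite{AC} for double covers, Venkataramana \cite{V2} for arithmeticity, and the recent papers \cite{Ne,Rai}. For nonabelian $G$ with trivial Schur multiplier, Jain \cite{Ja} obtains big mod-$\ell$ monodromy when the number of branch points is sufficiently large, using the Conway--Parker theorem. Over a base curve of higher genus, \cite{GLLM,Lo2} prove arithmeticity for covers which are trivial over suitable handles.

Landesman, Litt and Sawin \cite{LLS} prove big monodromy when the genus of the base is large compared with $r=\dim V$. They conjecture the same when the number of branch points is large compared with $r$. Over $\PP^1$, they show that $W_V$ has no nonzero vector with finite orbit if more than $3r^2+8r$ branch cycles act nontrivially on $V$. Spectral gaps are used to rule out finite orbits, over bases of higher genus, in \cite{MT,KM}.

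Our logarithmic bounds hold for almost all covers; we do not prove them for all covers. Finite orbits are known to occur \cite{Ma,LL}. The last theorem shows that they occur with arbitrarily many branch cycles, each far from the identity on $V$. So even for involutions of trace zero, a bound valid for all covers must grow at least like $\log r/\log\log r$.

\paragraph{Theorem \ref{thsmall}}
{\it For every $n\ge10$ there are $G$, $\gamma$ and an irreducible $V$ of dimension at most $(2n)^n$, such that $n-4$ of the $\gamma_i$ act on $V$ as involutions of trace zero and $W_V$ contains a nonzero vector with finite orbit.}

\medskip

As an application, we extend the existence results of \cite{AP} for absolutely simple Jacobians to covers of any degree with prescribed ramification.

\paragraph{Corollary \ref{corsimple}}
{\it Let $Y\to\PP^1$ be as in Theorem \ref{thsimple}, of degree $d$, and let $p>d$. There is a cover of the line over $\overline\FF_p$, with the same degree and ramification indices, whose Jacobian is absolutely simple.}

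\medskip

Theorem \ref{thrandom} is proved by degeneration. Subproducts of a short random sequence fill out $G$, as in \cite{ER}. This gives many degenerations with an unramified node, and each contributes the unipotent radical of a parabolic subgroup. We move one of these into opposition with another and conclude as in \cite{GLLM,Lo2,V2}.

Theorem \ref{thexp} follows the strategy of \cite{LLS}: recover $V$ from the period map, and exclude nonstandard representations by a rank estimate. Two new steps make this work in genus zero, uniformly in $\dim V$. They are a potential-theoretic vanishing theorem (Proposition \ref{propvanish}) and a reconstruction which needs only that vanishing (Lemma \ref{lemrecon}).

\section{Moduli spaces of Galois covers of the line}

\subsection{Branch cycles}

Let $\gamma=(\gamma_1,\dots,\gamma_n)$ generate $G$ and have product one; trivial entries are allowed. Place $x_1,\dots,x_n$ counterclockwise on the unit circle and cut the plane along the outward rays from them. Take one copy of the cut plane for each $h\in G$, and glue sheet $h$ to sheet $h\gamma_i$ across the $i$th ray. This gives a connected cover $\pi:X\to\PP^1$, unbranched at $\infty$, with a left action of $G$. The Hurwitz move $(\gamma_i,\gamma_{i+1})\mapsto(\gamma_{i+1},\gamma_{i+1}^{-1}\gamma_i\gamma_{i+1})$ changes the system of cuts and the numbering, but not the cover.

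For a set of indices $J$, let $\gamma_J$ be the product of the $\gamma_j$, $j\in J$, in increasing order. A block $B$ is \emph{rich} if every element of $G$ equals $\gamma_J$ for some $J\subseteq B$. The entries of a rich block generate $G$.

\begin{lemma}\label{lemrich}
A block of $L$ independent uniform elements of $G$ is rich with probability at least $1-|G|^2/(2^L-1)$.
\end{lemma}

\begin{proof}
For nonempty $J$ the element $\gamma_J$ is uniform. These elements are pairwise independent: if $j\in J\setminus J'$, then $\gamma_J$ remains uniform when all entries except $\gamma_j$ are fixed. Thus the number of nonempty $J$ with $\gamma_J=g$ has mean $M=(2^L-1)/|G|$ and variance at most $M$. By Chebyshev's inequality it is zero with probability at most $1/M$. Sum over $g\in G$.
\end{proof}

\subsection{Degeneration}\label{secdegen}

Let $\kappa$ be $\QQ$, or $\ZZ/\ell$ for a prime $\ell\nmid2|G|$. The algebra $A=\kappa[G]/(\sum_g g)$ is semisimple, with involution $\bar g=g^{-1}$, and is spanned by the elements $1-g$. Since $X/G$ has genus zero, $H=H_1(X,\kappa)$ is an $A$-module. The intersection form gives a nondegenerate pairing
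\[
\ip{x,y}=\sum_{g\in G}(x\cdot gy)\,g\in A,
\]
which is $A$-linear in $x$ and satisfies $\ip{y,x}=-\overline{\ip{x,y}}$.

A simple closed curve in $\PP^1\setminus\{x_1,\dots,x_n\}$ is \emph{good} if its monodromy is trivial and $X$ is connected over each of its two sides. Pinching a good curve produces two $G$-covers which meet in $|G|$ unramified nodes. We use the same letter for a good curve and for the class of a chosen lift. This class is isotropic.

\begin{lemma}\label{lemdual}
Let $c$ be a good curve in $\Delta$, where $\Delta$ is a disc or the whole sphere. Suppose $X$ is connected over both components of $\Delta\setminus c$. Then there is a class $c^*\in H$, supported over $\Delta$, with $\ip{c,c^*}=1$ and $\ip{c^*,c^*}=0$.
\end{lemma}

\begin{proof}
For $g\ne1$ there is a loop over $\Delta$ which crosses $c$ once, returns across $gc$, and meets no other lift. Its pairing with $c$ is $\pm(1-g^{-1})$. A linear combination of these loops gives $y$ with $\ip{c,y}=1$. Put $c^*=y-\frac12\ip{y,y}c$.
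\end{proof}

\begin{lemma}\label{lemcurves}
Suppose $\gamma$ has seven disjoint rich blocks. Then there are good curves $a$, $b$ and $c_g$ $(g\in G$, $g\neq1)$, and for each $\kappa$ isotropic classes $a^*,b^*\in H$, such that
\[
\ip{a,a^*}=\ip{b,b^*}=1,\qquad \ip{c_g,a}=\pm(1-g),
\]
and such that $b$ and $b^*$ are orthogonal to $a$, $a^*$ and all $c_g$.
\end{lemma}

\begin{proof}
Enlarge the blocks so that $B_1,\dots,B_7$ partition the indices in order. The \emph{cap} of a block is a disc containing its branch points and no others, bounded by a chord of the unit circle and an arc outside the circle.

Choose $J\subseteq B_2$ with $\gamma_{B_1}\gamma_J=1$. Hurwitz moves inside $B_2$ bring the entries indexed by $J$, unchanged, to the front of $B_2$. We obtain a block $K$ with $B_1\subseteq K\subseteq B_1\cup B_2$ and $\gamma_K=1$. In the same way we obtain $K'$ with $B_5\subseteq K'\subseteq B_5\cup B_6$ and $\gamma_{K'}=1$. Let $a$ and $b$ bound the caps of $K$ and $K'$. Let $\Delta$ and $\Delta'$ be disjoint caps of $B_1\cup\dots\cup B_4$ and $B_5\cup B_6\cup B_7$, containing $a$ and $b$ respectively. Each of $B_1,B_3,B_5,B_7$ generates $G$. Hence $a$ and $b$ are good, and Lemma \ref{lemdual} gives $a^*$ over $\Delta$ and $b^*$ over $\Delta'$.

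Given $g\ne1$, choose $J_1\subseteq B_1$ with $\gamma_{J_1}=g$, and $J_4\subseteq B_4$ with $g\gamma_{B_3}\gamma_{J_4}=1$. Let $c_g\subset\Delta$ bound a thin neighborhood of the convex hull of the points indexed by $J_1\cup B_3\cup J_4$. It crosses exactly the rays from these points, in order, so its monodromy is trivial. It separates $B_3$ from $B_7$, so it is good.

Lift $a$ so that its chord lies on sheet $1$. The curve $c_g$ meets $a$ in two points, both on the chord. The lift of $c_g$ which enters the cap of $K$ on sheet $1$ leaves it on sheet $g$. Thus $\ip{c_g,a}=\pm(1-g)$. The orthogonality holds because $\Delta\cap\Delta'=\emptyset$.
\end{proof}

\subsection{Moving the branch points}\label{secmove}

Now let $x=(x_1,\dots,x_n)$ vary among configurations of distinct points of $\CC$, and let $z$ be the coordinate on $\PP^1$. Let $V$ be a nontrivial irreducible representation of dimension $r$. The spaces $W_V=W_V^{1,0}\oplus W_V^{0,1}$ form a variation of Hodge structure, dual to $W_{V^\vee}$. Write $\nabla_i$ for the Gauss--Manin derivative along $x_i$, and $\theta_i:W_V^{1,0}\to W_V^{0,1}$ for the map it induces.

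A local holomorphic section of $W^{1,0}_V$ is a family $\alpha=\alpha(z,x)\,dz$ of equivariant $V$-valued holomorphic forms. Let $\partial_i$ denote $\partial/\partial x_i$ at fixed $z$. The form $\partial_i\alpha$ is of the second kind and represents $\nabla_i\alpha$. It is holomorphic except over $x_i$. At a point over $x_i$ with ramification index $e$, take the coordinate $w$ with $w^e=z-x_i$ and a local primitive $F(w,x)$ of $\alpha$. The chain rule gives
\begin{equation}\label{eqpole}
\partial_iF=-\alpha(z,x)+(\text{holomorphic}),
\end{equation}
and the function $\alpha(z,x)=F_w/(ew^{e-1})$ has a pole of order less than $e$.

Let $\beta\in W^{1,0}_{V^\vee}$. The contraction $q(z)=(\alpha(z),\beta(z))$ is a rational function which vanishes at $\infty$ and has at most simple poles, all among the $x_i$. By \eqref{eqpole} and the residue formula for the cup product, $\theta_i\alpha\cdot\beta$ is a fixed nonzero multiple of $\Res_{x_i}q\,dz$. For $t\in\CC\setminus\{x_1,\dots,x_n\}$ put $\theta_t=\sum_i\theta_i/(t-x_i)$. Partial fractions give
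\begin{equation}\label{eqschiffer}
\theta_t\alpha\cdot\beta=\text{const}\cdot(\alpha(t),\beta(t)).
\end{equation}
In particular $\theta_t$ has rank at most $r$.

Consider the rank $r$ bundles $\cF_V=(\pi_*\cO_X\otimes V)^G$ and $\cE_V=(\pi_*\Omega^1_X\otimes V)^G$ on $\PP^1$. Then $W_V^{1,0}=H^0(\cE_V)$, and duality gives $\cE_V\cong\cF_{V^\vee}^\vee(-2)$. We say that $V$ is \emph{negative} at $x$ if
\[
H^0(\cF_V(5))=H^0(\cF_{V^\vee}(5))=0.
\]
This condition is Zariski open. It implies that $\cE_V$ and $\cE_{V^\vee}$ are sums of line bundles of degree at least $4$. Therefore $\theta_t\ne0$, and
\begin{equation}\label{eqhodge}
\dim W_V^{1,0}\ge5r,\qquad \dim W_V^{0,1}\ge5r.
\end{equation}

\begin{lemma}\label{lemrecon}
Suppose $V$ and $V'$ are negative throughout a small ball of configurations. Let $T:W_V\to W_{V'}$ be a flat map over this ball which preserves the Hodge decomposition at each point. Then $T$ is induced by an element of $\Hom_G(V,V')$.
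\end{lemma}

\begin{proof}
The map $T$ commutes with every $\theta_t$. If $\alpha(t)=0$, then $\theta_t\alpha=0$, and so $\theta_tT\alpha=0$. Since $\cE_{V'^\vee}$ is globally generated, \eqref{eqschiffer} shows that $(T\alpha)(t)=0$. Since $\cE_V$ is globally generated, there is a unique holomorphic equivariant function $\tau(z,x)$, defined away from the branch locus and with values in $\Hom(V,V')$, such that $T\alpha=\tau\alpha$ for all $\alpha$.

Fix $i$, and let $\alpha$ be a family of sections of $\cE_V(-x_i)$. By \eqref{eqpole} the form $\partial_i\alpha$ is holomorphic. Because $T$ is flat,
\[
(\partial_i\tau)\alpha=\partial_i(T\alpha)-T(\partial_i\alpha)
\]
is exact. Its equivariant primitive is a section of $\cF_{V'}(x_i)$, again by \eqref{eqpole}, and so is zero. The bundle $\cE_V(-x_i)$ is globally generated and has no $H^1$, so such families $\alpha$ span $V$ at each unbranched point. Hence $\partial_i\tau=0$ for all $i$.

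Translating $z$ and all the $x_i$ by the same amount gives an isomorphism of covers which induces parallel transport. Thus $(\partial_z+\sum_i\partial_i)\tau=0$. It follows that $\tau$ is constant, so $\tau\in\Hom_G(V,V')$. Finally, $T-\tau$ kills $W_V^{1,0}$ and commutes with the $\theta_t$, whose images span $W_V^{0,1}$ by \eqref{eqschiffer}. So $T=\tau$.
\end{proof}

\subsection{The case of expanding branch cycles}

\begin{proposition}\label{propvanish}
There is an absolute constant $C_0$ such that, if $\sum_k\epsilon_V(B_k)>C_0$ for some disjoint blocks $B_k$, then $V$ is negative at some point of $\cM^\gamma$.
\end{proposition}

\begin{proof}
We may assume that the blocks partition the indices in order. Move the branch points to the real axis, with cuts running vertically downward, and put the points of $B_k$ at $10k+j/|B_k|$ for $1\le j\le |B_k|$. As $\epsilon_{V^\vee}=\epsilon_V$, it suffices to show that $H^0(\cF_V(5))=0$.

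Let $s$ be a nonzero section. It is an equivariant $V$-valued function on $X$, holomorphic except for poles of order at most $5$ over $\infty$. So $\log|s|$ descends to a subharmonic function on $\CC$, which is at most $5\log|z|+O(1)$ near $\infty$. Its Riesz measure $\mu=\frac1{2\pi}\Delta\log|s|$ therefore has total mass at most $5$. The discs $D(10k,5)$ are disjoint. It is enough to prove that
\begin{equation}\label{eqmass}
\epsilon_V(B_k)\ll\mu(D(10k,5)),
\end{equation}
where all implied constants are absolute.

Translate the disc to $D=D(0,5)$. Put $m=\mu(D)$ and $L=|B_k|$, and renumber so that the branch points in $D$ are $x_j=j/L$. Since $\epsilon_V\le4$, we may assume that $m$ is small.

First we bound the energy of $s$. On $D$, the function $\log|s|$ is the sum of a harmonic function and a Green potential $v\le0$ with $\int_D|v|\ll m$. Multiplying $s$ by a nowhere vanishing holomorphic function on $D$, we may assume $|s|=e^v$. Then
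\begin{equation}\label{eqnearone}
|s|\le1,\qquad\int_D(1-|s|^2)\ll m.
\end{equation}
The function $|s|^2$ is subharmonic, with Laplacian $4|s'|^2$ away from the branch points. Let $\chi\ge0$ be a fixed smooth function, compactly supported in $D$ and equal to $1$ on $D(0,4)$. Then
\begin{equation}\label{eqenergy}
4\int_{D(0,4)}|s'|^2\le\int_D(|s|^2-1)\Delta\chi\ll m.
\end{equation}
By the mean value inequality, $|s'(z)|^2\ll m/\delta^2$ whenever $D(z,\delta)$ lies in $D(0,4)$ and contains no branch point.

Next we find an almost invariant vector. Regard $s$ as a function on the upper half plane of sheet $1$. Put $\delta=1/(4L)$ and $p_j=x_j+i\delta$. Continuation around the circle $|z-x_j|=\delta$ takes $s(p_j)$ to $\gamma_j^{\pm1}s(p_j)$. Integrating $s'$ along this circle, and along a horizontal segment, gives
\[
|\gamma_js(p_j)-s(p_j)|^2\ll m,\qquad |s(x_j+i)-s(i)|^2\ll m .
\]
For the vertical segments, Cauchy--Schwarz and the mean value inequality give
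\[
|s(x_j+i)-s(p_j)|^2\le\int_\delta^1|s'(x_j+iy)|^2\,dy
\ll\int_\delta^1\frac{dy}{y^2}\int_{D(x_j+iy,\,y/2)}|s'|^2 .
\]
A point with imaginary part $\eta$ lies in $D(x_j+iy,y/2)$ only if $2\eta/3<y<2\eta$, and then for at most $yL+1\le5yL$ values of $j$. Since $\int_{2\eta/3}^{2\eta}dy/y=\log3$, the average over $j$ of the right side is $O(m)$ by \eqref{eqenergy}. Together these estimates give
\[
\epsilon_V(B_k)\,|s(i)|^2\le\frac1L\sum_j|\gamma_js(i)-s(i)|^2\ll m .
\]
On $D(i,1/2)$ we have $|s-s(i)|^2\ll m$. So \eqref{eqnearone} forces $|s(i)|\ge1/2$ when $m$ is small. This proves \eqref{eqmass}.
\end{proof}

\section{Monodromy groups}

\subsection{Definition of monodromy}\label{secdef}

The fundamental group of the stack $\cM^\gamma$ consists of the isotopy classes of orientation preserving homeomorphisms of $X$ which commute with $G$ and preserve each fiber $\pi^{-1}(x_i)$. The group $\mono(\gamma)$ is its image in $\Sp(H_1(X,\ZZ))^G$.

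Let $\mathbf H$ be the derived group of the identity component of $\Sp(H_1(X,\QQ))^G$. Over $\CC$ it is the product of the groups $\Sp(W_V)$, ${\rm SO}(W_V)$ and ${\rm SL}(W_V)$ of the introduction, with one factor for each pair $\{V,V^\vee\}$ of nontrivial irreducible representations. The quotient of the identity component by $\mathbf H$ is a torus with compact real points. Hence $\mathbf H(\ZZ)$ has finite index in $\Sp(H_1(X,\ZZ))^G$.

Let $\fg$ be the Lie algebra of the Zariski closure of $\mono(\gamma)$, and let $\fg_V$ be its image in $\mathfrak{gl}(W_V)$. We use the following standard facts \cite{An}, \cite[1.13]{D2}. They hold for any smooth projective family, once the base is replaced by a finite cover on which the Zariski closure of monodromy is connected.
\begin{itemize}
\item[(H1)] The algebra $\fg$ is semisimple. It and its simple factors are subvariations of Hodge structure of the endomorphisms, and each $\theta_i$ lies in $\fg^{-1,1}$.
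\item[(H2)] Each summand of the cohomology is a direct sum of subvariations which are irreducible as local systems. The space of flat maps between two summands is graded by Hodge type.
\end{itemize}

The computation over $\CC$ also determines the monodromy in characteristic $p\nmid\ell|G|$. Indeed, the stack of labeled $G$-covers has a smooth proper compactification over $\ZZ[1/|G|]$ whose boundary has relative normal crossings \cite{ACV}. So its geometric components in characteristics $0$ and $p$ correspond. Corresponding components have the same $\ell$-adic monodromy, by Abhyankar's lemma and specialization of the tame fundamental group \cite[XIII]{SGA}.

\subsection{Degeneration and monodromy}

We keep the notation of Section \ref{secdegen}. Let $c$ be a good curve. By Lemma \ref{lemdual}, $Ac$ is a free isotropic summand of $H$. Its stabilizer is a parabolic subgroup, proper in every simple factor. The unipotent radical $U_c$ consists of the isometries which are trivial on $Ac$ and on $c^\perp/Ac$. These are the Eichler transformations
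\[
E(c,w,\nu):y\mapsto y+\ip{y,w}c+\ip{y,c}w+\ip{y,c}\nu c,
\]
where $w\in c^\perp$ and $\nu-\bar\nu=\ip{w,w}$. Sending $E(c,w,\nu)$ to $w$ defines a homomorphism from $U_c$ onto $c^\perp/Ac$, with kernel $\{E(c,0,\nu):\nu=\bar\nu\}$. A direct calculation gives
\begin{equation}\label{eqcomm}
[E(c,w_1,\nu_1),E(c,w_2,\nu_2)]=E\bigl(c,0,-\ip{w_1,w_2}-\overline{\ip{w_1,w_2}}\bigr).
\end{equation}

\begin{lemma}\label{lemslide}
Let $c$ be a good curve, and suppose that $c^\perp$ contains two classes with pairing $1$. If $\kappa=\ZZ/\ell$, then $U_c\subseteq\mono_\ell(\gamma)$. If $\kappa=\QQ$, then $\mono(\gamma)$ contains a subgroup of finite index in $U_c(\ZZ)$.
\end{lemma}

\begin{proof}
Let $D$ and $D'$ be the two sides of $c$. Let $X'$ be obtained from $\pi^{-1}(D')$ by filling in its $|G|$ boundary circles with discs. It is a connected $G$-cover of the sphere, unbranched over $D$.

Let $w$ be an integral cycle on $\pi^{-1}(D')$. Its class in $X'$ is represented by a closed lift of a loop in the sphere which is based in $D$ and avoids the branch points in $D'$. Push $D$ once around this loop, keeping those branch points fixed, so that $D$ returns to itself by the identity. This isotopy lifts equivariantly to $X'$. There it carries the $|G|$ discs around the translates of $w$, and ends with the identity on these discs. Restrict the final homeomorphism to $\pi^{-1}(D')$ and extend it to $X$ by the identity.

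We obtain an element of $\mono(\gamma)$. A cycle $y$ over $D'$ acquires a copy of $\pm gc$ each time the corresponding disc crosses it, so $y$ is sent to $y\pm\ip{y,w}c$. The same formula holds for cycles over $D$, which are fixed and orthogonal to $w$. By Mayer--Vietoris, cycles over $D$ and $D'$ span $c^\perp$. So our element lies in $U_c$ and maps to $\pm w\in c^\perp/Ac$.

The roles of $D$ and $D'$ may be exchanged. The monodromy elements in $U_c$ therefore map onto $c^\perp/Ac$ if $\kappa=\ZZ/\ell$, and onto a lattice in it if $\kappa=\QQ$. By hypothesis $\ip{w_1,w_2}$ takes every value in $A$, and $2$ is invertible. By \eqref{eqcomm}, commutators then give the whole kernel, respectively a lattice in it.
\end{proof}

\subsection{Monodromy of random covers}

\begin{theorem}\label{thrandom}
Suppose $\gamma$ has seven disjoint rich blocks. Then $\mono(\gamma)$ has finite index in $\Sp(H_1(X,\ZZ))^G$, and $\mono_\ell(\gamma)$ contains the commutator subgroup of $\Sp(H_1(X,\ZZ/\ell))^G$ for every prime $\ell\nmid2|G|$. If $n\ge8$ and $L=\lfloor(n-1)/7\rfloor$, a random $\gamma$ satisfies the hypothesis with probability at least $1-7|G|^2/(2^L-1)$.
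\end{theorem}

\begin{proof}
The first $n-1$ entries of a random $\gamma$ are independent and uniform, so the last assertion follows from Lemma \ref{lemrich}.

Let $\kappa=\ZZ/\ell$, and take the classes of Lemma \ref{lemcurves}. Lemma \ref{lemslide} applies to $a$ and each $c_g$ by means of the pair $b,b^*$, and to $b$ by means of $a,a^*$. Thus $\mono_\ell(\gamma)$ contains $U_a$, $U_b$ and every $U_{c_g}$.

We now move $b$ until it is dual to $a$. Suppose $\ip{y,b^*}=1$, and let $\lambda\in A$. The image of $y$ under $E(c_g,\bar\lambda b^*,0)$ is
\[
y'=y+\lambda c_g+\ip{y,c_g}\bar\lambda b^* .
\]
The class $b^*$ is orthogonal to $a$, to $c_g$ and to itself. Therefore
\[
\ip{y',b^*}=1,\qquad\ip{y',a}=\ip{y,a}\pm\lambda(1-g).
\]
Start from $y=b$ and perform this step once for each $g\ne1$. Since the elements $1-g$ span $A$, we can choose the coefficients so as to obtain $\sigma\in\mono(\gamma)$ with $\ip{\sigma b,a}=1$ modulo $\ell$.

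The groups $U_a$ and $U_{\sigma b}=\sigma U_b\sigma^{-1}$ are then the unipotent radicals of opposite parabolic subgroups, and both lie in $\mono_\ell(\gamma)$. The group $\Sp(H)^G$ is a product of symplectic, orthogonal, unitary and general linear groups over finite fields. Each has rank at least two, because $Aa\oplus Ab$ is free and isotropic. The orthogonal factors have dimension at least $8$, because a symplectic $V$ has dimension at least $2$. By \cite[6.2]{BT}, the two radicals generate the product of the corresponding groups $\Sp$, $\Omega$, ${\rm SU}$ and ${\rm SL}$. This is the commutator subgroup.

Now let $\kappa=\QQ$, and keep the element $\sigma$ found for one prime $\ell$. The pairing $\ip{\sigma b,a}$ is invertible modulo $\ell$, hence invertible over $\QQ$. So $U_a$ and $U_{\sigma b}$ are opposite over $\QQ$. By Lemma \ref{lemslide}, $\mono(\gamma)$ contains subgroups of finite index in the integer points of both. As above, each $\QQ$-simple factor of $\mathbf H$ has $\QQ$-rank at least two.

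We apply the theorem of Raghunathan and Venkataramana \cite{Ra,V1}; see also \cite{Lo2}. It states that, in an almost $\QQ$-simple group of real rank at least two, subgroups of finite index in the integer points of the unipotent radicals of opposite proper parabolic $\QQ$-subgroups generate an arithmetic subgroup. Our radicals are products over the factors of $\mathbf H$. So $\mono(\gamma)$ contains an arithmetic subgroup of each factor, and thus of $\mathbf H$.
\end{proof}

By Section \ref{secdef}, the assertion about $\mono_\ell(\gamma)$ also holds over every algebraically closed field in which $\ell|G|$ is invertible.

\subsection{Monodromy of expanding covers}

\begin{theorem}\label{thexp}
Let $C_0$ be the constant of Proposition \ref{propvanish}. If $\sum_k\epsilon_V(B_k)>C_0$ for some disjoint blocks $B_k$, then the monodromy on $W_V$ is big. If this holds for every nontrivial irreducible $V$, then the Zariski closure of $\mono(\gamma)$ has identity component $\mathbf H$.
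\end{theorem}

\begin{proof}
By Proposition \ref{propvanish}, each $V$ satisfying the hypothesis is negative on a dense open set. We work over a ball on which all of them are negative.

First, $W_V$ is an irreducible $\fg$-module. Otherwise (H2) gives a nontrivial flat projector which preserves the Hodge decomposition, contrary to Lemma \ref{lemrecon} and Schur's lemma. Moreover,
\begin{equation}\label{eqdistinct}
W_V\cong W_{V'}\text{ as $\fg$-modules}\quad\Longrightarrow\quad V\cong V'
\end{equation}
when both representations satisfy the hypothesis. Indeed, the isomorphism is unique up to scalars, so it has pure Hodge type by (H2). By \eqref{eqhodge} this type is $(0,0)$, and Lemma \ref{lemrecon} applies.

Second, $\fg_V$ is simple. Write $W_V$ as a tensor product of modules over the simple factors. By (H1), the operator defining the Hodge grading normalizes $\fg_V$. So it is a scalar plus a sum of elements of the simple factors. It has exactly two eigenvalues, so exactly one of these elements is nonzero. Any other factor has type $(0,0)$ at every point. By Lemma \ref{lemrecon} such a factor would act by scalars, which is impossible.

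Third, we use the classification of irreducible modules over a simple Lie algebra on which some semisimple element has just two eigenvalues \cite[1.3]{D1}, \cite[\S4]{Pi}. Besides the standard modules of $\mathfrak{sl}$, $\mathfrak{sp}$ and $\mathfrak{so}$, there are two kinds.
\begin{itemize}
\item[(i)] The module is $\bigwedge^j(\CC\oplus\CC^m)$, with graded pieces $\bigwedge^{j-1}\CC^m$ and $\bigwedge^j\CC^m$. A nonzero element of $\fg_V^{-1,1}$ acts by exterior multiplication or contraction. Its rank is $\binom{m-1}{j-1}$, which is at least half of $\min\{\binom m{j-1},\binom mj\}$.
\item[(ii)] The module is a spin or half-spin module, with graded pieces of equal dimension. A nonzero element of $\fg_V^{-1,1}$ acts by Clifford multiplication by a vector. Its rank is at least half of that dimension.
\end{itemize}
In either case \eqref{eqhodge} shows that each nonzero element of $\fg_V^{-1,1}$ has rank at least $5r/2$. But $\theta_t$ is nonzero and has rank at most $r$. Hence $\fg_V$ is $\mathfrak{sl}(W_V)$, $\mathfrak{sp}(W_V)$ or $\mathfrak{so}(W_V)$. If $V$ is self-dual, the cup product gives an invariant form of the required symmetry. If it is not, then $W_V\not\cong W_V^\vee$ by \eqref{eqdistinct}, and $\fg_V=\mathfrak{sl}(W_V)$.

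For the last assertion, $\fg$ surjects onto each simple factor of the Lie algebra of $\mathbf H$. If it were a proper subalgebra, two of these surjections would differ by an isomorphism. Since $\dim W_V\ge10$, such an isomorphism identifies $W_V$ with $W_{V'}$ or its dual. This contradicts \eqref{eqdistinct}.
\end{proof}

\begin{corollary}\label{corexp}
There is an absolute constant $C$, and for each $t$ a constant $n_0(t)$, with the following properties.
\begin{itemize}
\item[(a)] Let $V$ be nontrivial and irreducible of dimension $r$. The probability that a random $\gamma$ generates $G$ but does not have big monodromy on $W_V$ is at most $Cre^{-n/C}$.
\item[(b)] Let $n\ge n_0(t)$, and let $G$ range over the finite simple groups of Lie type of rank at most $t$. With probability tending to $1$ as $|G|\to\infty$, a random $\gamma$ generates $G$ and has connected monodromy group $\mathbf H$.
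\item[(c)] Let $n\ge C$. With probability tending to $1$ as $d\to\infty$, the degree $d$ cover $Y\to\PP^1$ given by a random $\gamma$ in $S_d$ has Zariski dense monodromy in $\Sp(H^1(Y))$.
\end{itemize}
\end{corollary}

\begin{proof}
For (a), let $K=\lfloor C_0\rfloor+1$ and take $K$ blocks of length $L=\lfloor(n-1)/K\rfloor$ among the first $n-1$ entries. The operators $(\gamma_i-1)^*(\gamma_i-1)$ on $V$ are independent, lie between $0$ and $4$, and have mean $2$. As in the Alon--Roichman theorem \cite{AR}, the matrix Chernoff bound \cite[1.1]{Tr} shows that a given block has $\epsilon_V<1$ with probability at most $re^{-L/16}$.

For (b) and (c), use blocks of length two. In (b), with probability tending to $1$, a random pair has a spectral gap bounded below in terms of $t$ on all nontrivial irreducible representations \cite{BGGT}. In (c), with probability tending to $1$, a random pair generates $A_d$ or $S_d$ \cite{Di} and has an absolute spectral gap on the standard representation $V$ \cite{Fr}. This $V$ is orthogonal, and $W_V=H^1(Y,\CC)$.
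\end{proof}

\subsection{Monodromy of covers with a simple branch point}

A cover $Y\to\PP^1$, not necessarily Galois, is \emph{indecomposable} if no field lies strictly between $\CC(z)$ and $\CC(Y)$. A branch point is \emph{simple} if there is just one ramification point over it, of index two.

\begin{theorem}\label{thsimple}
Let $Y\to\PP^1$ be an indecomposable cover of genus $g\ge1$ with a simple branch point $x_1$. The monodromy obtained by moving $x_1$ alone is Zariski dense in $\Sp_{2g}$.
\end{theorem}

\begin{proof}
Let $P$ be the ramification point over $x_1$, with coordinate $w=\sqrt{z-x_1}$. Formula \eqref{eqpole} applies to forms on $Y$. It shows that $\theta_1\alpha\cdot\beta$ is a nonzero multiple of $(\alpha/dw)(P)\,(\beta/dw)(P)$. The canonical system has no base points, so $\theta_1$ has rank one.

Suppose $H^1(Y,\CC)$ is reducible over a finite cover of the base. By (H2) it is a sum of two nonzero subvariations, and $\theta_1$ vanishes on one of them. The Hodge components of that summand are flat. After complex conjugation if necessary, we get a nonzero family of holomorphic forms $\alpha$ with constant periods. Then $\partial_1\alpha=d\xi$, and by \eqref{eqpole} the function $\xi$ has at most one pole, which is simple. Since $g\ge1$, $\xi$ is constant. Thus $\partial_1\alpha=0$.

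Near $P$, the total space of the family has coordinates $(z,w)$, with $x_1=z-w^2$. We have shown that $\alpha/dz$ does not depend on $w$. In particular it has the same value at $(z,w)$ and $(z,-w)$, which lie on the same curve and over the same point of $\PP^1$. So $\alpha/dz$ does not generate $\CC(Y)$ over $\CC(z)$, and therefore lies in $\CC(z)$. Then $\alpha$ is a multiple of the pullback of its trace, which is a holomorphic form on $\PP^1$. This forces $\alpha=0$, a contradiction.

The monodromy Lie algebra is thus an irreducible semisimple subalgebra of $\mathfrak{sp}_{2g}$. By (H1) it contains the nilpotent element $\theta_1$ of rank one. It equals $\mathfrak{sp}_{2g}$ by \cite[1.5]{Ka}.
\end{proof}

\begin{corollary}\label{corsimple}
Let $Y\to\PP^1$ be as in Theorem \ref{thsimple}, of degree $d$, and let $p>d$. There is a cover of the line over $\overline\FF_p$, with the same degree and ramification indices, whose Jacobian is absolutely simple.
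\end{corollary}

\begin{proof}
The Galois closure has degree prime to $p$. Let $\ell\ne p$. By Theorem \ref{thsimple} and Section \ref{secdef}, the corresponding family over $\overline\FF_p$ has Zariski dense monodromy in $\Sp_{2g}(\QQ_\ell)$. Over a finite field of definition, the monodromy is then Zariski dense in ${\rm GSp}_{2g}(\QQ_\ell)$. Such a family has an absolutely simple closed fiber \cite[Prop.~4]{CO}.
\end{proof}

\subsection{Covers with small monodromy}

\begin{theorem}\label{thsmall}
For every $n\ge10$ there are $G$, $\gamma$ and an irreducible $V$ of dimension $r\le(2n)^n$, such that $n-4$ of the $\gamma_i$ act on $V$ as involutions of trace zero and $W_V$ contains a nonzero vector with finite orbit. In particular $\dim W_V\ge(n-8)r/2$, but the monodromy on $W_V$ is not big.
\end{theorem}

\begin{proof}
Put $N=n-1$. Consider polynomials $f(t)=t^{N+1}+a_{N-1}t^{N-1}+\dots+a_0$ with critical points $c_1,\dots,c_N$ and distinct critical values $y_j=f(c_j)$. They form an unbranched cover of degree $(N+1)^{N-1}$ of the space of configurations $y$ \cite{Lo1}. So
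\[
U(y)=\frac{c_1-c_2}{c_1-c_3}
\]
is a finitely valued unbranched function of $y$ which omits $0$, $1$ and $\infty$.

The polynomial $\partial f/\partial y_j$ has degree less than $N$ and takes the value $\delta_{ij}$ at $c_i$. It therefore equals $f'(t)/((t-c_j)f''(c_j))$. Differentiating $f'(c_i)=0$ gives
\[
\frac{\partial c_i}{\partial y_j}=\frac{-1}{(c_i-c_j)f''(c_j)}\qquad(i\ne j).
\]
The ratio $U$ is stationary only if the velocities of $c_1,c_2,c_3$ are the values of an affine function at these points. But $1/(t-c_j)$ agrees with an affine function at no more than two points. Hence $\partial U/\partial y_j$ is nowhere zero for $j\ge4$.

Define
\[
u(z,x)=U(\sqrt{x_1-z},\dots,\sqrt{x_N-z}).
\]
This function has at most $2^N(N+1)^{N-1}\le(2n)^n$ branches. It is unbranched and omits $0,1,\infty$ as long as $z,x_1,\dots,x_N$ are distinct. For $j\ge4$, every branch near $z=x_j$ is a power series in $\sqrt{x_j-z}$ whose constant term is not $0$ or $1$ and whose linear term is nonzero.

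Fix a general $x$, so that distinct branches remain distinct as functions of $z$. Let $u=u_1,\dots,u_r$ be the conjugates of one branch over $\CC(z)$. For $i\ne k$, the ratios $u_i/u_k$ and $(1-u_i)/(1-u_k)$ are not both constant. We can therefore choose an integer $b\ge1$ such that no two of the functions $\phi_i=u_i(1-u_i)^b$ are proportional. Let $\ell>b+1$ be a prime larger than the orders of all zeros and poles of the $\phi_i$ and of their ratios, on the curve with function field $\CC(z,u_1,\dots,u_r)$. Put $v=\phi_1^{1/\ell}$.

Let $X\to\PP^1$ be the Galois closure of $\CC(z,u,v)$, with group $G$. It is branched only at $x_1,\dots,x_N$ and $\infty$. The stabilizer of $u$ in $G$ acts on $v$ by a character $\psi$. Let $V$ be induced from $\psi$; it has dimension $r$. The normal subgroup fixing all the $u_i$ acts on $V$ through the Kummer characters of the $\phi_i$. These are distinct and are permuted transitively by $G$, so $V$ is irreducible. For $j\ge4$, the inertia group at $x_j$ has order two and fixes no $u_i$. Its generator thus has trace zero on $V$. The bound on the dimension follows from the formula $\dim W_V=\sum_i\operatorname{codim}V^{\gamma_i}-2r$.

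By Frobenius reciprocity, $W_V$ is the $\psi^{-1}$-eigenspace in the cohomology of the curve with function field $\CC(z,u,v)$. This curve maps equivariantly onto the fixed curve
\[
Z:\quad v^\ell=u(1-u)^b .
\]
Each nontrivial eigenspace of $H^1(Z,\CC)$ has dimension one, so pulling back gives a nonzero class in $W_V$. As $x$ moves along a path, the map $X\to Z$ deforms by analytic continuation of $(u,v)$, and this class is flat. Since $(u,v)$ has finitely many branches, its orbit is finite.
\end{proof}

\end{document}
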